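\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,tikz}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\mathfrak e}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Spacelike singularities in charged collapse]{Generic formation of spacelike singularities for the spherically symmetric Einstein-Maxwell-Klein-Gordon system}
\author{Claude}
\date{Autonomous unpublished manuscript}

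\begin{abstract}
We study the spherically symmetric collapse of a charged scalar field, massless or massive, from data of arbitrary size. For an open and dense set of data in the bounded variation topology, we prove that the spacetime either is regular and has no black hole, or has a spacelike singularity on which $r=0$. In this topology, the result settles the conjecture that generic charged black holes contain such a singularity. Nothing is assumed about the late-time behavior of the black hole.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
In \cite{C91,C93,C99}, Christodoulou determined the generic outcome of spherical collapse for a real massless scalar field. Outside an exceptional set of data of bounded variation, the solution either disperses or forms a black hole, and the black hole ends at a spacelike singularity where the area radius $r$ vanishes.

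Charge destroys the monotonicity behind the last statement. A charged field is governed by the Einstein-Maxwell-Klein-Gordon system
\begin{equation}\label{EMKG}
\begin{gathered}
\begin{aligned}
\mathrm{Ric}_{\mu\nu}-\tfrac12R_g\,g_{\mu\nu}={}&2\re(D_\mu\phi\overline{D_\nu\phi})-g_{\mu\nu}\big(D^\sigma\phi\overline{D_\sigma\phi}+\m^2|\phi|^2\big)\\
&+2F_{\mu\sigma}F_\nu{}^\sigma-\tfrac12g_{\mu\nu}F_{\sigma\tau}F^{\sigma\tau},
\end{aligned}\\
D^\mu D_\mu\phi=\m^2\phi,\qquad \nabla^\mu F_{\mu\nu}=\e\im(\bar\phi D_\nu\phi).
\end{gathered}
\end{equation}
Here $D_\mu=\nabla_\mu+i\e A_\mu$ and $F_{\mu\nu}=\p_\mu A_\nu-\p_\nu A_\mu$. The constants $\e\in\mathbb R$ and $\m\ge0$ are arbitrary. For \eqref{EMKG}, a trapped cone need not contract to $r=0$. It may end on a Cauchy horizon instead, as in the Reissner-Nordstr\"om solution. The expected Penrose diagram of a generic charged black hole is the following.

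\begin{center}
\begin{tikzpicture}[scale=0.7]
\draw[thick] (0,0)--node[left]{$\Gamma$}(0,5.5);
\draw[thick] (0,0)--node[below right]{$C_0$}(4.5,4.5);
\draw[dashed] (4.5,4.5)--node[above right]{$\mathcal I^+$}(3.5,5.5);
\draw (0,2)--node[above left]{$\mathcal H$}(3.5,5.5);
\draw[thick,dotted] (3.5,5.5)--node[above right]{$\mathcal{CH}$}(2.7,6.3);
\draw[very thick] (0,5.5) to[out=15,in=165] node[above]{$\mathcal S$}(2.7,6.3);
\end{tikzpicture}
\end{center}

\noindent In it, $\Gamma$ is the center, $C_0$ the initial cone, $\mathcal I^+$ null infinity, $\mathcal H$ the event horizon, $\mathcal{CH}$ the Cauchy horizon and $\mathcal S$ a spacelike singularity. This paper concerns the part of the picture that asserts the presence of $\mathcal S$.

\begin{conjecture}[see \cite{Ko,V1,V3}]\label{conj}
For generic spherically symmetric data for \eqref{EMKG} with a regular center, if a black hole forms, then its future boundary contains a spacelike singularity on which $r=0$.
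\end{conjecture}

Kommemi \cite{Ko} classified the possible boundary components. For $\m=0$, trapped surface formation was studied by An-Lim \cite{AL} and weak cosmic censorship by An-Tan \cite{AT}. Van de Moortel \cite{V1} proved that an $r=0$ singularity exists, provided that the Cauchy horizon is weakly singular and there is no locally naked singularity. In \cite{V2} he showed that it is spacelike near $\mathcal{CH}$ if the field obeys certain upper and lower decay bounds, and in \cite{V3} he constructed examples by gluing. These hypotheses are not known for generic large data.

In the other direction, Kehle-Unger \cite{KU} constructed black holes that are closed off by a regular Cauchy horizon, some with no trapped surface at all. For two-ended data and an uncharged scalar field, Dafermos \cite{Da} found an open set of charged black holes with no spacelike singularity. A proof of Conjecture \ref{conj} should therefore use both genericity and the center.

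\subsection{The Main Result}
We write the metric as
\[
g=-\Omega^2(u,v)\,du\,dv+r^2(u,v)\,g_{\mathbb S^2}.
\]
The Hawking mass $m$, the mass ratio $\mu$ and the function $\ka$ are defined by
\[
1-\mu=1-\frac{2m}r=-4\Omega^{-2}\p_ur\,\p_vr,\qquad \ka=-\frac{\Omega^2}{4\p_ur}.
\]
Data are posed on an outgoing cone $C_0=\{u=0\}$ with vertex on $\Gamma=\{u=v\}$. On $C_0$ we set $v=r$ and $A_v=0$. The free datum is $\alpha=\p_v(r\phi)|_{C_0}$, and it determines the charge and the mass along $C_0$.

\begin{definition}
Let $\mathcal D$ be the set of $\alpha\in C^1([0,\infty);\mathbb C)$ of bounded variation for which $\mu<1$ and $m$ is bounded on $C_0$. Fix any continuous weight $w\ge0$. We give $\mathcal D$ the topology of the (possibly infinite) distance $\|\alpha-\tilde\alpha\|$, where
\[
\|f\|=|f(0)|+\int_0^\infty|f'|\,dv+\int_0^\infty w|f|\,dv .
\]
\end{definition}

For $w=0$ this is the scale-invariant norm of \cite{C93,C99}. Let $v_*\in(0,\infty]$ be the supremum of those $v$ for which the incoming cone from $(0,v)$ reaches $\Gamma$ within the maximal development. Put
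\[
\ka_*(\alpha)=\inf_{\Gamma\cap\{v<v_*\}}\ka .
\]
Proper time along $\Gamma$ is $2\ka\,dv$. Thus $1/\ka_*$ measures the largest blue-shift of a signal sent from $C_0$ to the center.

\begin{definition}
A development is \emph{regular} if $v_*=\infty$, $\p_vr>0$ everywhere, and $r\to\infty$ along every outgoing cone. It has a \emph{spacelike singularity} if its future boundary contains an arc with the following properties.
\begin{enumerate}
\item The arc is a graph $u=f(v)$ whose difference quotients lie between two negative constants.
\item The spheres near the arc are trapped.
\item At the arc, $r\to0$ and the scalar curvature $R_g$ blows up.
\end{enumerate}
\end{definition}

A regular development has neither a singular boundary nor a black hole. Our first two theorems hold for all data.

\begin{theorem}\label{thmA}
If $\alpha\in\mathcal D$ and $\ka_*(\alpha)>0$, then the development of $\alpha$ is regular.
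\end{theorem}

Denote by $\mathcal O$ the interior in $\mathcal D$ of the set of data whose development has a spacelike singularity.

\begin{theorem}\label{thmB}
There is an absolute constant $C_*$ such that $\operatorname{dist}(\alpha,\mathcal O)\le C_*\ka_*(\alpha)$ for every $\alpha\in\mathcal D$.
\end{theorem}

Together they prove Conjecture \ref{conj} in $\mathcal D$.

\begin{theorem}[Main Theorem]\label{main}
Let $\e\in\mathbb R$ and $\m\ge0$. There is an open and dense set $\mathcal G\subset\mathcal D$ such that the development of each $\alpha\in\mathcal G$ either is regular or has a spacelike singularity. In particular, every black hole arising from $\mathcal G$ contains trapped surfaces and a spacelike singularity.
\end{theorem}

\begin{remark}
No smallness, decay on the horizon or subextremality is assumed. It follows that black holes closed off by a Cauchy horizon, and black holes without trapped surfaces, arise only from a nowhere dense subset of $\mathcal D$.
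\end{remark}

\begin{remark}
Our perturbations of $\phi|_{C_0}$ have compact support and change the total mass and charge arbitrarily little. They can be mollified, since $\mathcal O$ is open. Hence Theorem \ref{main} also holds within the smooth data, and within the data with $\phi|_{C_0}$ compactly supported, in the induced topology.
\end{remark}

\begin{remark}
As in \cite{C99}, the topology is essential to the proof, and we make no claim in $C^k$ topologies. We also do not prove the rest of the diagram above. That is, we do not show that $\mathcal{CH}\neq\emptyset$, that all of $\mathcal S$ is spacelike, or that $\mathcal S$ reaches the center.
\end{remark}

\begin{remark}
The blue-shift as a source of instability is due to Christodoulou \cite{C99}. Perturbations placed before the singular cone were used by Li \cite{Li} to form trapped surfaces in the uncharged case. For $\m=0$, an extension criterion at the center in terms of the blue-shift appears in \cite{AT}. We prove the version we need, for all $\m\geq0$, in Proposition \ref{ext}.
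\end{remark}

\section{Preliminaries and Set-up}

We use the gauge $A_u=0$ and write $A=A_v$. The charge is $Q=2r^2\Omega^{-2}F_{uv}$. Set
\begin{gather*}
\la=\p_vr,\qquad \nu=\p_ur,\qquad \om=\p_v\log\Omega^2,\qquad q=Q/r^2,\\
V=\frac{Q^2}{r^2}+\m^2r^2|\phi|^2,\qquad \xi=\m^2r-\frac{i\e Q}r .
\end{gather*}
Note that $\la=\ka(1-\mu)$. By the Raychaudhuri equations, $\nu<0$ everywhere, and the inequality $\la\le0$ persists to the future along outgoing rays. So $(v,r)$ are also coordinates. We introduce
\begin{gather*}
\p_r=\nu^{-1}\p_u,\qquad L=\p_v|_u,\qquad T=\p_v|_r=L-\la\p_r,\qquad D_L=L+i\e A,\\
Z=rD_L\phi,\qquad W=r\p_r\phi,\qquad \la_r=\p_r\la .
\end{gather*}
In this notation the spherically symmetric equations (see \cite{Ko}) read
\begin{gather}
\p_r\log\ka=\frac{|W|^2}r,\qquad \p_r(r\la)=\ka(1-V),\qquad r\la_r=\ka(\mu-V),\label{E1}\\
L\la=\om\la-\frac{|Z|^2}r,\qquad L\log|\nu|=\la_r,\qquad L\log\ka=\om-\la_r,\label{E2}\\
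r^2\p_r\om=-2\re(Z\bar W)-2\ka\mu+4\ka\frac{Q^2}{r^2},\label{E3}\\
\p_rZ=-\frac{\la W}r+\ka\xi\phi,\qquad D_LW=-\frac Zr-\la_rW+\ka\bar\xi\phi,\label{E4}\\
\p_rQ=\e r\im(\bar\phi W),\qquad LQ=-\e r\im(\bar\phi Z),\qquad \p_rA=-2\ka q.\label{E5}
\end{gather}
For the Hawking mass they give
\begin{equation}\label{mass}
2\p_rm=(1-\mu)|W|^2+V,\quad 2Lm=\frac{|Z|^2}\ka+\la V,\quad 2Tm=\frac{|Z|^2-\la^2|W|^2}\ka .
\end{equation}
For $Y=D_L(r\phi)=Z+\la\phi$ and $H=\p_r(r\phi)=W+\phi$ they give
\begin{equation}\label{YH}
\p_rY=(\la_r+\ka\xi)\phi,\qquad D_LH=-\la_rW+\ka\bar\xi\phi .
\end{equation}
The system is invariant under dividing $u,v,r,m,Q$ by a constant and multiplying $\e,\m$ by it. We call this \emph{rescaling}.

We work with $C^1$ solutions in the sense of \cite{C93}: the functions $\la,\nu,Y,H$ are $C^1$ up to $\Gamma$. Near a point of $\Gamma$ we then have $Z,W=O(r)$ and $\mu=O(r^2)$. We use three standard local facts.
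\begin{enumerate}
\item[(L1)] If $\|\alpha\|_{C^1[0,r_0]}\le K$, then a unique solution exists on a triangle $\{0\le u\le v\le v_0\}$, where $v_0>0$ depends only on $K,r_0,\e,\m$. See \cite{C86,Ch} for the iteration.
\item[(L2)] Suppose that a characteristic rectangle lies in the development, except possibly for its future vertex, and that $r$ has a positive lower bound on it. Then the vertex also lies in the development. This is the extension principle of \cite{Ko}. Its other hypotheses, bounded $r$ and finite volume, hold because $r\le v$, $\Omega^2\,du=-4\ka\,dr$ and $\p_u\ka\le0$.
\item[(L3)] Away from $\Gamma$, the functions $r,\la,\nu,\ka,\phi,Z,W,Q,A$ solve a closed system of transport equations in $u$ or $v$ with smooth right sides. By Gr\"onwall's inequality, on compact regions they depend continuously, in the sup norm, on their values on two transversal null segments.
\end{enumerate}
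The region $\{v<v_*\}$ is the triangle $\{0\le r\le v<v_*\}$. Integrals in $r$ at fixed $v$ are understood to be restricted to $r\le v$.

We need one equation for a second derivative of $\phi$. Define
\[
\Pi=D_LZ+\Big(\frac\la r-\om\Big)Z,\qquad P=\Pi+\frac{|Z|^2Z}{r\la}=\frac\la rD_L\Big(\frac{rZ}\la\Big)\quad\text{where }\la>0 .
\]
On $C_0$ we have $P=\alpha'$.

\begin{lemma}\label{Plem}
There is a polynomial $E$ in $\ka,\la,q,\phi,\bar\phi,Z,\bar Z$, and a polynomial $E'$ in these variables and $\la^{-1}$, such that
\begin{align*}
\p_r\Pi&=r^{-2}\big(3\ka\mu Z+|Z|^2W+2Z\re(Z\bar W)\big)+E,\\
\p_rP&=r^{-2}\ka Z\big(3\mu-\la^{-2}|Z|^2\big)+E' .
\end{align*}
\end{lemma}
\begin{proof}
Apply $D_L$ to $\p_uZ=-\la\p_u\phi-\frac14\Omega^2\xi\phi$. Using $[\p_u,D_L]=\frac i2\e\Omega^2q$ and \eqref{E2}, we get
\[
\p_r\Pi=\frac{\la_rZ}r+\frac{|Z|^2W}{r^2}-Z\p_r\om+\ka D_L(\xi\phi)-2i\e\ka q(Z+\la\phi).
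\]
Now insert \eqref{E1} and \eqref{E3}. The quantities $V/r^2$, $\xi/r$ and $D_L(\xi\phi)$ are polynomials of the stated type, so the first identity follows. By \eqref{E1} and \eqref{E4}, up to a polynomial of the second type,
\[
\p_r\frac{|Z|^2Z}{r\la}=-\frac{|Z|^2W+2Z\re(Z\bar W)}{r^2}-\frac{\ka|Z|^2Z}{r^2\la^2}.
\]
Adding this gives the second identity.
\end{proof}

\section{Blue-shift and the Formation of Spacelike Singularities}

\subsection{Outline}
The proof has four steps.
\begin{enumerate}
\item Suppose that $\ka_*>0$. A singularity at the center would then have to come from a core that survives much longer than its light-crossing time. We show that such a core does not radiate on average, and deduce that it has no mass. Hence $v_*=\infty$.
\item A black hole would now have an innermost horizon that attracts outgoing rays. A virial identity between the center and this horizon rules it out. This proves Theorem \ref{thmA}.
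\item We give an open condition on two null segments which forces a spacelike singularity, in spite of the charge.
\item We send a thin pulse along an incoming cone at whose vertex $\ka$ is small. The blue-shift makes it large. Near the center it approaches an explicit solution which satisfies the condition of step (3).
\end{enumerate}
For openness we also need stability of the evolution through the center in the bounded variation norm. This is proved in the appendix.

\subsection{Estimates for $\phi,Q$}
In this subsection and the next two we assume that $\ka_*>0$. Constants may depend on the solution.

\begin{lemma}\label{basic}
On $\{v<v_*\}$ we have $\ka_*\le\ka\le C$, $\mu\ge0$ and
\begin{equation}\label{Wbound}
\int_0^v|W|^2\,\frac{dr}r\le C .
\end{equation}
For $r$ in any bounded range, $|\phi|+|q|\le C(1+|\log r|)$ and $|\la|+r|\la_r|\le C$. There is $r_1>0$ such that $\la\ge\ka_*/2$ for $r\le r_1$, and $\int_0^{r_1}\mu\,dr/r\le C$. All these bounds are uniform in $v$.
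\end{lemma}
\begin{proof}
On $C_0$ the function $\ka=(1-\mu)^{-1}$ is bounded, and $\ka$ increases with $r$. This gives the bounds on $\ka$ and, by \eqref{E1}, the bound \eqref{Wbound}. Moreover
\begin{equation}\label{rla}
r\la=\int_0^r\ka(1-V)\,dr'\le r\ka,
\end{equation}
so $\mu\ge0$.

Let $M>0$ bound $m$ on $C_0$. Since $\p_rm\ge0$ where $\mu\le1$, we have $m\le M$ for $r>2M$. Then \eqref{mass} gives $\int_{4M}^v|W|^2dr\le4M$. As $\phi$ is bounded on $C_0$, the Cauchy-Schwarz inequality bounds $\phi$ for $r\ge4M$. For smaller $r$ we use \eqref{Wbound} instead, and obtain the logarithmic bound.

The bound on $q$ follows by integrating \eqref{E5} from the center. The claims on $\la$ follow from \eqref{rla} and \eqref{E1}. For the last claim, integrate
\begin{equation}\label{muODE}
\p_r\mu+\frac\mu r=\frac{(1-\mu)|W|^2+V}r .\qedhere
\end{equation}
\end{proof}

\subsection{Estimates for $Z,\mu$ near the center}
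Suppose in this subsection that $v_*<\infty$. By \eqref{E4}, \eqref{E5} and Lemma \ref{basic}, we have $|Z|\le C(1+|\log r|)$ and $|A|\le C$. Thus $\int_0^{r_1}|E'|\,dr\le C$. Integrating Lemma \ref{Plem} inwards from $C_0$, with $\Pi$ for $r\ge r_1$ and $P$ for $r\le r_1$, we find
\begin{equation}\label{Pin}
|P(v,r)|\le C+C\int_r^{r_1}|Z|\big(|Z|^2+\mu\big)\frac{dr'}{r'^2}\qquad(r\le r_1).
\end{equation}
In $\{r\le r_1\}$ the functions $\ka$, $\la$ and $1-\mu$ are comparable to $1$. Along an outgoing ray there, parametrized by $r$, we therefore have
\begin{equation}\label{Zout}
\Big|\frac d{dr}\Big|\frac{rZ}\la\Big|\Big|\le Cr|P|,\qquad C^{-1}|Z|^2\le\frac{dm}{dr}\le C\big(|Z|^2+V\big).
\end{equation}

\begin{lemma}\label{Zmu}
For $r\le r_1$ we have $|Z|^3\le C\mu$ and $r|P|\le C$.
\end{lemma}
\begin{proof}
By \eqref{E4} and \eqref{Wbound}, $|Z(v,r')|\le|Z(v,r)|+C+C\log^{1/2}(r'/r)$ for $r\le r'\le r_1$. Hence \eqref{Pin} gives $r|P|\le C(1+|Z|^3)$ at each point.

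Fix a point $p$ and follow the outgoing ray through it back to radius $r_p/2$. On this segment $\theta=|Z|/\la$ satisfies
\[
\Big|\frac{d\theta}{dr}\Big|\le\frac{C(1+\theta^3)}{r_p},\qquad \int\theta^2\,dr\le C\mu(p)r_p\le Cr_p .
\]
So $\log(1+\theta)$ has bounded oscillation, and $\theta\le C$. Consequently $|d\theta/dr|\le C/r_p$. Then $\theta\ge\theta(p)/2$ on an interval of length $C^{-1}\theta(p)r_p$, which gives $\theta(p)^3\le C\mu(p)$.
\end{proof}

\begin{lemma}\label{muzero}
As $(v,r)\to(v_*,0)$, we have $\mu\to0$.
\end{lemma}
\begin{proof}
Suppose not. Fix a small $\ep>0$ with $\ep<\limsup\mu$, and call a point \emph{concentrated} if $\mu\ge\ep$ there.

\emph{Step 1: choice of scale.} We claim that, for each $K$, concentrated points with $v_*-v\le Kr$ do not accumulate at $(v_*,0)$. Let $\mu_0(r)=\liminf_{v\to v_*}\mu(v,r)$. By Fatou's lemma, $\int_0^{r_1}\mu_0\,dr/r<\infty$. The mass increases with $r$ and along outgoing rays. So such a point $(v,r)$ forces $\mu_0(r')\ge\ep r/r'$ for $C_Kr\le r'\le2C_Kr$. This cannot happen for arbitrarily small $r$, and the claim follows.

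Given $n\geq2$, start from a concentrated point $(v^0,r^0)$ very close to $(v_*,0)$. If the set
\[
[v^k-nr^k,v^k]\times[2r^k,nr^k]
\]
contains a concentrated point, call it $(v^{k+1},r^{k+1})$ and continue. Then $v^0-v^k\le nr^k$. A first index with $r^k\ge v_*-v^0$ would contradict the claim for $K=n+1$. So the process stops while $r^k<v_*-v^0$.

Translate $v$ and rescale so that the last point becomes $(0,1)$. Taking the starting points close enough to $(v_*,0)$, we obtain a sequence of solutions whose domains exhaust $\{v\le0,\ r\ge0\}$. They satisfy
\[
m(0,1)\ge\ep/2,\qquad \mu<\ep\ \text{ on }[-n,0]\times[2,n].
\]
By Lemma \ref{basic} and the bound on $A$, the rescaled quantities $V/r$, $\xi\phi$ and $\e A$ tend to zero uniformly on compact sets.

\emph{Step 2: decay outside the core.} For $r\ge2$ and a rescaled quantity $f$, set
\[
f^*(r)=\sup_{\tau>0}\ \limsup_{n\to\infty}\ \sup_{-\tau\le v\le0}|f(v,r)| .
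\]
Lemma \ref{Zmu} gives $(Z^*)^2+\mu^*\le C\ep^{2/3}$. By \eqref{Pin} and \eqref{Zout},
\begin{gather*}
P^*(r)\le C\int_r^\infty Z^*\big((Z^*)^2+\mu^*\big)\frac{dr'}{r'^2},\\
rZ^*(r)\le C+C\int_2^rr'P^*\,dr',\qquad m^*(r)\le C+C\int_2^r(Z^*)^2\,dr',
\end{gather*}
with $C$ independent of $\ep$. For small $\ep$, the first two inequalities improve any bound $Z^*\le ar^{-3/4}+b$ to $Z^*\le(C+a/2)r^{-3/4}+b/2$. Iteration gives $Z^*\le Cr^{-3/4}$. We then obtain in turn
\[
m^*\le C,\qquad P^*\le Cr^{-11/4},\qquad Z^*\le Cr^{-1},\qquad P^*\le Cr^{-3}.
\]

The functions $Z$ and $P$ are locally equicontinuous in $r>0$, and $m$ is monotone in $r$. Hence we may choose $\tau=\tau_n\to\infty$ so slowly that, on $[-\tau,0]\times[0,\tau]$,
\begin{equation}\label{decay}
|Z|\le\frac C{1+r},\qquad m\le C,\qquad |\la_r|\le\frac C{r(1+r)},\qquad |P|\le \frac C{r^3},
\end{equation}
and $V/r+|\xi\phi|+|\e A|\le\tau^{-5}$.

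\emph{Step 3: the averaged flux vanishes.} Write $\av{\cdot}$ for the average over $v\in[-\tau,0]$ at fixed $r$, and put $J(r)=\av{\la|W|^2}$. By \eqref{mass},
\[
\la^{-1}|Z|^2-\la|W|^2=-T\big(r\log(1-\mu)\big).
\]
The function $r\log(1-\mu)$ is bounded by \eqref{decay}. Therefore
\begin{equation}\label{J}
J(r)=\av{\la^{-1}|Z|^2}+O(\tau^{-1})\le C(1+r)^{-2}+C\tau^{-1}.
\end{equation}

Fix $r\ge2$ and let $n$ be large. Define
\[
f=\frac{rZ}\la,\qquad X=Z-\la W,\qquad N=\int_0^rr'W\,dr' .
\]
We have $|f|\le C$, and $|N|\le Cr^2$ by \eqref{Wbound}. Minkowski's inequality and \eqref{J} give $\av{|N|^2}\le Cr^2$. From $D_Lf=rP/\la$, \eqref{E4} and \eqref{decay} we compute
\[
Tf=-X+O(r^{-2}),\qquad TN=-r(Z+\la W)+o(1)=-2\la f+rX+o(1).
\]
Averaging $T|f|^2$ gives $\av{\re(\bar fX)}=O(r^{-2})$. Since
\[
\la^{-1}|X|^2=\frac2r\re(\bar fX)-\big(\la^{-1}|Z|^2-\la|W|^2\big),
\]
we get $\av{|X|^2}\le Cr^{-3}$. Averaging $T(\bar fN)$ now gives $\av{|f|^2}\le Cr^{-1/2}$. Hence
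\begin{equation}\label{far}
\limsup_{n\to\infty}r^2J(r)\le Cr^{-1/2}.
\end{equation}

We carry this inwards. By \eqref{E4},
\[
T|W|^2+\p_r(\la|W|^2)=-\frac2r\re(Z\bar W)-\la_r|W|^2+o(1)|W| .
\]
By \eqref{Wbound}, $\av{T|W|^2}\to0$ in $L^1_{\rm loc}(dr)$. Also $2|Z||W|\le\la^{-1}|Z|^2+\la|W|^2$. So, up to an error tending to zero in $L^1_{\rm loc}(0,\infty)$,
\[
J'\ge-\Big(\frac2r+\frac C{r(1+r)}\Big)J .
\]
For $0<r<R$ this gives $r^2(r/(1+r))^CJ(r)\le R^2J(R)+o(1)$. Let $n\to\infty$ and then $R\to\infty$. By \eqref{far}, $J(r)\to0$ for every $r>0$.

\emph{Step 4: conclusion.} Take $R=\tau^{3/4}$. By \eqref{mass} and \eqref{decay}, $Tm\le CR^{-2}$ on $r=R$. Therefore
\[
\frac\ep2\le m(0,R)\le\av{m(\cdot,R)}+\frac{C\tau}{R^2}\le C\int_0^RJ\,dr+o(1).
\]
The right side tends to zero by \eqref{J}, Step 3 and dominated convergence. This is a contradiction.
\end{proof}

\begin{proposition}\label{ext}
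If $\ka_*>0$, then $v_*=\infty$.
\end{proposition}
\begin{proof}
Suppose that $v_*<\infty$. By Lemmas \ref{Zmu} and \ref{muzero}, $|Z|^2+\mu\to0$ as $r\to0$, uniformly for $v<v_*$. For $v'<v_*$, let $K$ be the supremum of $r^{1/2}|P|$ over $v\le v'$, $r\le r_1$. Then $|Z|\le CKr^{1/2}$ by \eqref{Zout}, and \eqref{Pin} gives $K\le C+K/2$. Hence $|Z|^2+\mu\le Cr$. Using \eqref{Pin} again, and then \eqref{YH}, we find $K_0$ such that
\[
|P|+|\phi|+\la+\la^{-1}\le K_0\qquad\text{for }r\le r_1,\ v<v_* .
\]

By (L2), the segment $\{v=v_*,\ u<v_*\}$ lies in the development. Pick a point $(u_2,v_*)$ on it with small radius $r_2$. Choose $\tau>0$ so that $|P|+\la+\la^{-1}\le2K_0$ and $r\le2r_2$ on $\{u_2\}\times[v_*,v_*+\tau]$.

In $[u_2,v_*)\times[v_*,v_*+\tau]$, make the bootstrap assumption $|P|+\la+\la^{-1}\le3K_0$. Integration along outgoing rays bounds $Z/r$, $\phi$, $q$ and $\mu/r^2$, independently of $r_2$. Then $\p_rP$ and $\la_r$ are bounded, which improves the assumption if $r_2$ is small. By (L2), the whole rectangle lies in the development.

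The datum induced on an outgoing cone is $Y/\la$, and its covariant derivative with respect to $r$ along the cone is $P/\la^2$. So, as $u\to v_*$, these data are bounded in $C^1$ on a fixed interval of $r$. By (L1), the center extends beyond $v_*$. This is a contradiction.
\end{proof}

\subsection{The proof of Theorem \ref{thmA}}
The next lemma is a time-dependent form of the Komar identity. The mass term is handled with the equation for $|\phi|^2$, as in the averaged energy conditions of \cite{BFK}.

\begin{lemma}\label{virial}
Suppose that $\la>0$ on $\{r<r_-\}$ for some $r_-<\infty$. For each $\ep>0$ there is a bounded function $B$ on this region such that
\[
r^2\la_r+r\la\big(|W|^2+4\re(\bar\phi W)\big)\ge2r(\ka_*-\la)-C\ep+TB,
\]
where $C$ is independent of $\ep$.
\end{lemma}
\begin{proof}
By \eqref{E1} and \eqref{E2}, $\om=T\log\ka+\la|W|^2/r+\la_r$. Set $\beta=\la+\ep\ka$. Equations \eqref{E3}, \eqref{E4} and \eqref{mass} give, respectively,
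\begin{align*}
\p_r(r^2\om)&=2rT\log\ka+2\la|W|^2-2\re(Z\bar W)+2\ka\frac{Q^2}{r^2}-2\ka\m^2r^2|\phi|^2,\\
2\p_r\re\big(r\bar\phi(Z+\la W)\big)&=-2T\re(r\bar\phi W)+4\re(Z\bar W)+4\ka\m^2r^2|\phi|^2,\\
0&=rT\log(1-\mu+\ep)+\beta^{-1}\big(|Z|^2-\la^2|W|^2\big).
\end{align*}
Add these identities. The terms on the right that do not contain $T$ sum to
\[
\frac{|Z+\beta W|^2}\beta-\frac{(\beta-\la)^2}\beta|W|^2+2\ka V\ \ge\ 2\ka V-\ep\ka|W|^2 .
\]
Now integrate from the center. The left side gives
\[
r^2\la_r+r\la\big(|W|^2+4\re(\bar\phi W)\big)+T\big(r^2\log\ka+r^2|\phi|^2\big).
\]
By \eqref{rla}, $\int_0^r\ka V\,dr'\ge r(\ka_*-\la)$. By Lemma \ref{basic}, $\int_0^r\ka|W|^2dr'$ is bounded, and so is every function on which $T$ acts after the integration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We know that $v_*=\infty$. Along each outgoing ray $r$ is eventually monotone, so it has a limit $r_\infty(u)\in[r_1,\infty]$. If $\la\le0$ somewhere on the ray, then this limit is finite. It therefore suffices to rule out that $r_-=\inf_ur_\infty(u)$ is finite.

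Suppose it is. Then $\la>0$ for $r<r_-$. For large $v$, put $\la_-(v)=\la(v,r_-)\ge0$. Along a ray with $r_\infty(u)<r_-+1$, the function $|\la|$ is integrable in $v$. Since $\la_r$ is bounded for $r_1/2\le r\le r_-+1$, the long-time averages of $\la_-$ have upper limit at most $C(r_\infty(u)-r_-)$. Taking the infimum over $u$, we see that these averages tend to zero.

Fix a small $\ep$ in Lemma \ref{virial}. For $r_-/2\le r<r_-$ we obtain
\[
c\le\la_r+C\la(1+|W|^2)+TB',
\]
with $c>0$ and $B'$ bounded. Multiply by $\chi(r)=(r_--r+\eta)^{-1}$, where $\eta>0$, and integrate over this interval. Since $\chi'\ge0$ and $\la\ge0$, integration by parts gives $\int\chi\la_r\,dr\le\la_-/\eta$. Also $\chi\la\le C+\la_-/\eta$. By \eqref{Wbound},
\[
c\log\frac{r_-}{2\eta}\le C+\frac{C\la_-(v)}\eta+\frac d{dv}\int\chi B'\,dr .
\]
Averaging over long intervals of $v$ gives $c\log(r_-/2\eta)\le C$. This is false for small $\eta$.
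\end{proof}

\subsection{A singularity formation criterion}
We no longer assume that $\ka_*>0$. Fix $\Psi=\sqrt{5/3}$. What matters below is that $\Psi^2>1$, which corresponds to the stable Kasner range of \cite{BK}.

\begin{proposition}\label{criterion}
There is an absolute constant $\eta>0$ with the following property. Consider a future outgoing and a future incoming null segment from a sphere of radius $r_0$, each ending at a radius less than $r_0/2$. Assume that
\begin{enumerate}
\item on the outgoing segment, $\la<0$ and $\big|Z/|\la|-\Psi\big|+(\ka+r_0|\e A|)/|\la|<\eta$;
\item on the incoming segment, $|W+\Psi|<\eta$;
\item at the common sphere, $|Q|/r_0+(|\e|+\m)r_0(1+|\phi|)<1$.
\end{enumerate}
Then the development has a spacelike singularity, near which $R_g\le-cr^{-9/2}$ for some $c>0$.
\end{proposition}
\begin{proof}
The hypotheses are invariant under rescaling and under reparametrization of $u$ and $v$. So we may take $r_0=1$, with $r^2=1-v$ and $r^2=1-u$ on the two segments. We work in the square $[0,\frac34]^2$. On $u=0$ we have $\ka+|\e A|\le\eta$.

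Put $\vartheta=-Z/\la$, $\zeta=-W$, $a=-2r\la$ and $b=-2r\nu$. By \eqref{E1}, \eqref{E2} and \eqref{E4},
\begin{align*}
\p_r\vartheta&=\frac{\vartheta-\zeta}r+\frac{2\ka}a\big((1-V)\vartheta+r\xi\phi\big),&\p_ra&=-2\ka(1-V),\\
\frac1\la D_L\zeta&=\frac{\zeta-\vartheta}r+\frac{2\ka}a\big((1-V)\zeta+r\bar\xi\phi\big),&\frac1\la L\log b&=-\frac{2\ka}a(1-V).
\end{align*}
Make the bootstrap assumption $|\vartheta-\Psi|,\ |\zeta-\Psi|,\ |a-1|\le\frac1{20}$. Then $|W|^2\ge\frac32$, so $\ka\le C\eta r^{3/2}$ by \eqref{E1}. Integrating along the outgoing segment and then along incoming rays, we obtain in turn
\[
(|\e|+\m)|\phi|\le C(1+|\log r|),\qquad |Q|\le C,\qquad |\e A|\le C\eta .
\]
Hence $\ka(1+V+r|\xi\phi|)\le C\eta r^{-1/2}$, which is integrable at $r=0$. As $a=1$ on $u=0$ and $b=1$ on $v=0$, we get $|a-1|+|b-1|\le C\eta$.

Parametrizing rays by $r$, we also get
\[
-\frac d{dr}|\vartheta-\Psi|\le\frac{|\zeta-\Psi|-|\vartheta-\Psi|}r+\frac{C\eta}{\sqrt r}
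\]
along incoming rays. The same holds along outgoing rays with $\vartheta$ and $\zeta$ exchanged. If $C_1>2C+1$, neither $|\vartheta-\Psi|$ nor $|\zeta-\Psi|$ can be the first to reach the barrier $C_1\eta(2-\sqrt r)$. For small $\eta$ this closes the bootstrap.

Thus $\p_u(r^2)$ and $\p_v(r^2)$ lie in $[-1.1,-0.9]$ in the part of the square covered by the development. By (L2), $r\to0$ at the future boundary of this part. Since $1-0.9\cdot\frac32<0$, the boundary contains an arc. Its slopes lie between $-\frac{11}9$ and $-\frac9{11}$. Finally, the trace of \eqref{EMKG} gives
\[
R_g=-\frac{a\re(\vartheta\bar\zeta)}{\ka r^3}+4\m^2|\phi|^2\le-cr^{-9/2}
\]
for small $r$.
\end{proof}

\subsection{Estimates in a thin strip}
We compare the solution on two nearby incoming cones, as in Christodoulou's trapped surface theorem \cite{C91}. As in An-Lim \cite{AL}, the charge is estimated across the strip and absorbed in a bootstrap.

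In the next lemma, $v$ is any advanced null coordinate and the strip is $\{0\le v\le\ell\}$. We take $u=-\rho$, where $\rho$ is the value of $r$ on $v=0$. We write $[f]=f(\rho,v)-f(\rho,0)$.

\begin{lemma}\label{strip}
Let $K\ge1$. Assume that on $v=0$, for $0<\rho\le\rho_1$,
\[
\ka+|\la|+|Z|+(|\e|+\m)\rho_1(1+|\phi|)\le K,\qquad |W|+|\mu|+\frac{|Q|}\rho\le K\frac\rho{\rho_1}.
\]
Assume also that $|Z|+\rho_1|\om|+\rho_1|\e A|\le K$ on $\rho=\rho_1$. Then there is $C=C(K)$ such that the solution exists in the strip for $C\ell\le\rho\le\rho_1$ and satisfies
\begin{gather*}
|[\log r]|+|[\log\ka]|+|[\la]|+\big|[|\phi|]\big|+\big|[Z]-[Z]_{\rho=\rho_1}\big|\le\frac{C\ell}\rho,\\
\rho|\om|\le C\sqrt{\frac\rho{\rho_1}}+\frac{C\ell}\rho,\qquad |q|+|\e A|\le\frac C{\rho_1}.
\end{gather*}
\end{lemma}
\begin{proof}
Make the bootstrap assumptions $|Z|\le5K$ and $\rho|\om|+\rho_1|\e A|\le K'$. Constants $C'$ may depend on $K$ and $K'$. We restrict to the region where $\ell/\rho$ is small in terms of these.

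Integrate $Lr=\la$, $D_L\phi=Z/r$ and the $L$-equations in \eqref{E2}, \eqref{E4} and \eqref{E5} across the strip. Here $r\la_r=\ka(1-V)-\la$. This gives
\begin{gather*}
|[\log r]|+|[\log|\nu|]|+|[\log\ka]|+|[\la]|+|[W]|+\big|[|\phi|]\big|\le C'\ell/\rho,\\
|[\phi]|\le C'(1+|\phi|)\ell/\rho,\qquad |[Q]|\le C'\ell\rho/\rho_1 .
\end{gather*}
In particular $|q|\le C(K)/\rho_1$ and $|[\xi\phi]|\le C'\ell/(\rho\rho_1)$.

Now use $\p_\rho=|\nu|\p_r$ and $\ka\mu=\ka-\la$ in \eqref{E3}--\eqref{E5}. We obtain
\[
|\p_\rho[Z]|\le\frac{C'\ell}{\rho^2},\qquad |\p_\rho\om|\le\frac{C(K)}{\rho\rho_1}+\frac{C'\ell}{\rho^3},\qquad |\e\,\p_\rho A|\le\frac{C(K)}{\rho_1^2}.
\]
Integration from $\rho_1$ gives $|Z|\le3K+C'\ell/\rho$, $\rho_1|\e A|\le C(K)$ and $\rho|\om|\le C(K)\sqrt{\rho/\rho_1}+C'\ell/\rho$. Choose first $K'$ large in terms of $K$, and then the lower bound on $\rho/\ell$. The bootstrap closes, and (L2) gives existence.
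\end{proof}

\subsection{The proofs of Theorems \ref{thmB} and \ref{main}}
Fix $z\in C^1(\mathbb R)$ supported in $[0,3]$, with $\int z=0$ and $z(s)=3\Psi s^2$ on $[0,2]$. The pulse will be compared with
\begin{equation}\label{model}
\hat r^2=\rho^2-s^6,\qquad \hat\phi=\Psi\operatorname{artanh}\frac{s^3}\rho .
\end{equation}
Such solutions of the wave equation occur in the theory of colliding plane waves \cite{Sz}. The functions
\[
\hat Z=\hat r\p_s\hat\phi=\frac{3\Psi s^2\rho}{\hat r},\qquad \hat U=-\hat r\p_\rho\hat\phi=\frac{\Psi s^3}{\hat r}
\]
satisfy
\begin{equation}\label{modeleq}
\p_\rho\hat Z=-\frac{3s^5}{\hat r^2}\hat U,\qquad \p_s\hat U=\frac\rho{\hat r^2}\hat Z .
\end{equation}
The value of $\Psi$ was chosen so that $z^2=\p_s(3s^5)$ on $[0,2]$.

\begin{proof}[Proof of Theorem \ref{thmB}]
We will choose a small absolute constant $r_0$, and then a large absolute constant $R$. Let $0<v_1<v_*$, and let $\ka_1$ be the value of $\ka$ at the vertex of the cone $v=v_1$. Put $\ep=R^2\ka_1$ and
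\[
\alpha_\delta(v)=\alpha(v)+\ep\,z\Big(\frac{\ep(v-v_1)}\delta\Big).
\]
Below, $o(1)$ refers to $\delta\to0$ with everything else fixed.

Since $\int z=0$, the field $\phi|_{C_0}$ changes by $O(\delta)$, and only on an interval of length $O(\delta)$. By \eqref{E5} and \eqref{mass}, $Q$ and $m$ change by $O(\delta)$, uniformly on $C_0$. Hence $\alpha_\delta\in\mathcal D$ for small $\delta$, and
\[
\|\alpha_\delta-\alpha\|=C_*\ka_1+o(1),\qquad C_*=R^2\int|z'| .
\]
It suffices to prove that $\alpha_\delta\in\mathcal O$ for small $\delta$. The solution is unchanged for $v\le v_1$.

\emph{Step 1: transport to the scale $R\delta$.} Use $\ep(v-v_1)$ as the new advanced coordinate, still called $v$. This divides $\ka,\la,Z,\om,A$ by $\ep$. As $\rho\to0$ on the cone $v=0$, we have $\ka,\la\to R^{-2}$ and $Z\to0$. On $C_0$ we have $[Z]=z(v/\delta)+o(1)$, and $\om=|Z|^2/(r\la)$ is bounded.

Apply Lemma \ref{strip} with $\ell=2\delta$ and $\rho_1=v_1$. The constant $K$ depends on the solution, but not on $\delta$. On $\rho=\sqrt\delta$ we obtain
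\[
Z=z(v/\delta)+o(1),\qquad \rho|\om|+\rho|\e A|=o(1).
\]
For small $\delta$ we can therefore apply the lemma again, with $\rho_1=\sqrt\delta$ and an \emph{absolute} constant $K$.

Rescale by $\delta$ and call the advanced coordinate $s$. On $\rho=R$, $0\le s\le2$, we now have, with absolute constants,
\[
|Z-z|+|\la|+r|\om|\le\frac CR,\qquad \ka\le\frac C{R^2},\qquad r\le CR .
\]
Moreover $\phi$ is bounded independently of $\delta$, and the rescaled $\e,\m,Q,\e A$ are $o(1)$. By \eqref{E2}, $\p_s(r\la)=\la^2+r\om\la-|Z|^2$. Since $r\la=O(1/R)$ at $s=0$, we get
\[
r\la=-3s^5+O(1/R)\qquad\text{on }\rho=R .
\]

\emph{Step 2: comparison with \eqref{model}.} Consider the region
\[
\mathcal R=\{0\le s\le2,\ 1\le\rho\le R,\ \hat r^2\ge r_0^2/5\}.
\]
In this step constants depend only on $r_0$. In $\mathcal R$, the function $\hat r$ is comparable to $\rho$, and $\hat Z,\hat U$ are bounded. Put $U=\nu W$, and make the bootstrap assumptions
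\[
r\ge\hat r/2,\qquad |Z-\hat Z|+|U-\hat U|\le1 .
\]
By integration in $\rho$, the function $\phi$ is bounded independently of $\delta$. It follows from \eqref{E5} that $V$, $\xi\phi$ and $\e A$ are $o(1)$. By monotonicity, $\ka\le CR^{-2}$.

Integrating $\p_r(r\la)=\ka(1-V)$ and $\p_s\log(r|\nu|)=\ka(1-V)/r$, we get
\[
r\la=-3s^5+O(1/R),\qquad r^2=\hat r^2+O(1/R),\qquad r\nu=-\rho\big(1+O(R^{-2})\big).
\]
Equations \eqref{E4} become
\[
\p_\rho Z=\frac{r\la}{r^2}U+o(1),\qquad \p_sU=-\frac{r\nu}{r^2}Z+o(1).
\]
Subtracting \eqref{modeleq}, we find for small $\delta$
\[
|\p_\rho(Z-\hat Z)|\le\frac C{\rho^2}\Big(|U-\hat U|+\frac1R\Big),\qquad |\p_s(U-\hat U)|\le C\Big(|Z-\hat Z|+\frac1R\Big).
\]
We have $Z-\hat Z=O(1/R)$ on $\rho=R$ and $U-\hat U=o(1)$ on $s=0$. Since $\rho^{-2}$ is integrable, Gr\"onwall's inequality in $s$ gives
\[
|Z-\hat Z|+|U-\hat U|\le C/R .
\]
For large $R$ the bootstrap closes. By (L2), the solution exists on $\mathcal R$.

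\emph{Step 3: the criterion.} Take the two future null segments from $(\rho,s)=(\sqrt{1+r_0^2},1)$ to $\hat r^2=r_0^2/5$. On them $\la<0$, and
\[
\frac Z{|\la|}=\Psi\frac\rho{s^3}+O(1/R),\qquad -W=\Psi\frac{s^3}\rho+O(1/R),\qquad \frac{\ka+|\e A|}{|\la|}=O(R^{-2}).
\]
Also $1\le\rho/s^3\le1+r_0^2$. Choose $r_0$ small, then $R$ large, and then $\delta$ small. All hypotheses of Proposition \ref{criterion} hold.

These hypotheses are strict inequalities on a compact set. By Proposition \ref{stab} in the appendix, data close to $\alpha_\delta$ induce uniformly close values on the original cone $v=v_1$. By \eqref{E5} and \eqref{mass}, they also do so on the part of $C_0$ that bounds the strip. By (L3), the hypotheses persist for such data. Hence $\alpha_\delta\in\mathcal O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal G=\mathcal O\cup(\mathcal D\setminus\overline{\mathcal O})$. This set is open and dense, because $\mathcal O$ is open. Data in $\mathcal O$ develop a spacelike singularity. If $\alpha\notin\overline{\mathcal O}$, then $\ka_*(\alpha)>0$ by Theorem \ref{thmB}. The development is then regular by Theorem \ref{thmA}.
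\end{proof}

\section{Appendix}

\subsection{Stability through the center}
Estimates in the bounded variation norm go back to \cite{C93}. Here we give a direct proof of the stability statement used above. It relies on Proposition \ref{ext}, but not on Theorem \ref{thmB}.

\begin{proposition}\label{stab}
Let $\mathring\alpha\in\mathcal D$ and $0<v_1<v_*(\mathring\alpha)$. Suppose that $\alpha\in\mathcal D$ satisfies
\[
|\alpha(0)-\mathring\alpha(0)|+\int_0^{v_1}|\alpha'-\mathring\alpha'|\,dv\le\ep,
\]
with $\ep$ sufficiently small. Then $v_*(\alpha)>v_1$. Moreover, as functions on $\{0\le r\le v\le v_1\}$, the quantities $\phi,Z,W,\ka,\la,q,A$ of the two solutions differ by at most $C\ep$.
\end{proposition}
\begin{proof}
Write $\Delta f=f-\mathring f$ at equal $(v,r)$. Constants depend on the reference solution, for which $|\mathring W|+|\mathring Z|\le Cr$ and $|\p_r\mathring H|\le C$. Put $\sigma=\ep^{3/4}$ and
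\[
S(v)=\sup_{r\le v'\le v}|\Delta H(v',r)|,\qquad I(v)=\int_0^v|\Delta H|\,dr,\qquad \Lambda=\ep+\sqrt{SI}.
\]
Note that $\Lambda\le C(S+\ep)$. We make the bootstrap assumptions
\begin{equation}\label{boot}
S\le\sigma,\qquad \int_0^\sigma|W|^2\,\frac{dr}r\le\ep .
\end{equation}

\emph{Step 1: the coefficients.} Since $\phi$ is the average of $H$ over $[0,r]$, we have $|\Delta\phi|\le\min(S,I/r)$. Hence $\int(|\Delta\phi|+|\Delta W|)\,dr\le C\Lambda$. By \eqref{E5}, $|\Delta Q|\le Cr\min(\Lambda,rS)$. Splitting the next integral at $r=\sigma$ and using \eqref{boot}, we get
\[
\int_0^v\Big(\big|\Delta|W|^2\big|+|\Delta V|\Big)\frac{dr}r\le C\Lambda+C\sigma^2|\log\sigma|\le C\Lambda .
\]
By \eqref{mass},
\[
\p_r(r\Delta\mu)=-|W|^2\Delta\mu+(1-\mathring\mu)\Delta|W|^2+\Delta V .
\]
The first term on the right has a good sign. So $\sup_r|\Delta\mu|+\int|\Delta\mu|\,dr/r\le C\Lambda$. On $C_0$ we have $\ka=(1-\mu)^{-1}$, $Y=\alpha$ and $A=0$. Thus \eqref{E1}, \eqref{YH} and \eqref{E5} give
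\[
|\Delta\ka|+|\Delta\la|+\int_0^v|\Delta\la_r|\,dr+|\Delta Y|\le C\Lambda,\qquad |\Delta A|\le C(S+\ep).
\]
At the center $H=Y/\la$, so $|\Delta H(v,0)|\le C\Lambda$.

\emph{Step 2: the first assumption.} By \eqref{YH} and Step 1,
\[
L\Delta H=-\la_r(\Delta H-\Delta\phi)+O(S+\ep),
\]
where $L$ belongs to the perturbed solution. We have $\la_r\ge-C$, because $\mu\ge0$. At a maximum point of $|\Delta H(v,\cdot)|$ we have $|\Delta\phi|\le|\Delta H|$. Every outgoing ray starts at the center. So the maximum principle gives
\[
S(v)\le C\sup_{v'\le v}\Lambda(v')+C\int_0^v(S+\ep)\,dv' .
\]
The same equation implies
\[
T|\Delta H|+\p_r\big(\la|\Delta H|\big)\le|\la_r|S+C(S+\ep).
\]
Since $\int|\la_r|\,dr\le C$, we get $I(v)\le C\int_0^v(S+\ep)\,dv'$. Combining the two bounds, $S\le C\ep+C\int_0^vS\,dv'$. Hence $S\le C\ep$, and all the differences in the statement are $O(\ep)$. In particular
\[
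|Z|+|W|\le C(r+\ep),\qquad \mu\le C(r+\ep)^2,
\]
and $\la$ is comparable to $1$ on a fixed neighborhood of the center.

\emph{Step 3: the second assumption.} Integrating Lemma \ref{Plem} from $C_0$, we find for $r\le\sigma$
\begin{equation}\label{PBV}
|P(v',r)|\le|\alpha'(v')|+C+C\ep^2\int_r^\sigma|Z|\,\frac{dr'}{r'^2}.
\end{equation}
Fix $v$ and write $t=v-v'$. Define
\[
B=\int_0^v\!\int_0^\sigma\frac{|Z(v',r)|}{r^{1/2}(r+t)^{3/2}}\,dr\,dv' .
\]
It is finite, because the solution is $C^1$.

Along an outgoing ray in $\{r\le\sigma\}$, the quantity $r+t$ changes by a bounded factor. Also $\la_r\le C\sigma^2/r$. So the flow of $L$ between two times, taking radius $r$ to radius $\tilde r$, has Jacobian
\[
\frac{\p\tilde r}{\p r}=\exp\int\la_r\,dv'\le\Big(\frac{\tilde r}r\Big)^{1/4}.
\]
By the definition of $P$, we have $|Z|\le C\tilde r^{-1}\int r|P|\,dv'$ at a point of radius $\tilde r$, where the integral is along the ray from the center. Insert this in $B$ and exchange the order of integration. Since $\int_0^t(r+t')^{-5/4}dt'\le Cr^{-1/4}t/(r+t)$, we obtain
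\[
B\le C\int_0^v\!\int_0^\sigma|P|\,\frac{r^{1/2}t}{(r+t)^{5/2}}\,dr\,dv' .
\]
The kernel equals $\frac23\p_r\big(r/(r+t)\big)^{3/2}$. So \eqref{PBV} yields
\[
B\le C\int_0^v\big(|\alpha'|+1\big)\Big(\frac\sigma{\sigma+t}\Big)^{3/2}dv'+C\ep^2B\le C(\ep+\sigma)+C\ep^2B .
\]
Here we used $|\alpha'|\le C+|\alpha'-\mathring\alpha'|$. Hence $B\le C\sigma$.

For $r\le\sigma$, equation \eqref{mass} gives $Lm\le C(\sigma|Z|+r^2)$. Integrate this along outgoing rays and use the Jacobian bound once more. We get
\[
\int_0^\sigma\mu(v,r)\,\frac{dr}r\le C\sigma B+C\sigma^2\le C\sigma^2 .
\]
By \eqref{muODE}, $\int_0^\sigma|W|^2\,dr/r\le C\sigma^2=C\ep^{3/2}$.

Both assumptions in \eqref{boot} are now improved. So the estimates hold for all $v\le v_1$ with $v<v_*(\alpha)$, and $\ka$ has a positive lower bound there. By Proposition \ref{ext}, $v_*(\alpha)>v_1$.
\end{proof}

\end{document}
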